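\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remarks}[lemma]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pb}{pb}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ham}{Ham}

\title[Thin barriers and covers by small balls]{Thin barriers and Poisson brackets of covers by small symplectic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

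\begin{document}

\begin{abstract}
In 2012, Polterovich attached to each finite open cover of a closed symplectic manifold a number $\pb$. It measures how far the subordinate partitions of unity are from Poisson commuting. The weak Poisson bracket conjecture says that $\pb$ is bounded away from zero on covers by displaceable sets. This is true on surfaces. We show that it is false on every closed symplectic manifold of dimension at least four. If the manifold is simply connected, then $\pb$ takes arbitrarily small values even on covers by symplectic balls of a prescribed capacity, however small.

Both results come from a Hamiltonian version of the barrier phenomenon of Opshtein and Schlenk. After a thin barrier is removed, a compact set of small volume can be moved by a Hamiltonian isotopy into any given connected open set that carries the fundamental group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
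\tableofcontents

\section{Introduction and main results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. The Poisson bracket invariant \cite{Po12,Po14} of a finite open cover $\cU=\{U_1,\dots,U_r\}$ of $M$ is
\[
\pb(\cU)=\inf_{\{f_i\}}\ \max_{x,y\in[-1,1]^r}
\Bigl\|\Bigl\{\sum_i x_if_i,\ \sum_j y_jf_j\Bigr\}\Bigr\| .
\]
The infimum runs over the smooth partitions of unity with $\supp f_i\subset U_i$. The invariant is positive when the $U_i$ are displaceable \cite{EP06,EPZ07,Po14}, and the basic problem is to bound it from below independently of the number of sets. In this paper we use symplectic barriers to show that for $2n\ge4$ there is no such bound, even when the sets are very small. We state the applications first, and the geometric theorem behind them in \S\ref{ss:general}.

\subsection{Covers by displaceable sets}
Write $e(\cU)$ for the largest displacement energy of a member of $\cU$. Polterovich \cite{Po14} proposed the inequality
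\begin{equation}\label{e:strong}
\pb(\cU)\ \ge\ C(M,\omega)/e(\cU).
\end{equation}
A more modest statement asks for no growth at all as the sets shrink. Payette \cite[\S1.3]{Pa18} calls a positive answer to the following question the \emph{weak Poisson bracket conjecture}.

\begin{question}\label{q:weak}
Is there a constant $C(M,\omega)>0$ such that $\pb(\cU)\ge C(M,\omega)$ for all finite open covers $\cU$ of $M$ by displaceable sets?
\end{question}

For surfaces the answer is yes, by Buhovsky--Logunov--Tanny \cite{BLT20}. In all other cases it is no.

\begin{thm}\label{t:weak}
Assume that $2n\ge4$. For every $\eps>0$ there is a finite open cover $\cU$ of $M$ by sets of displacement energy $<\eps$ and volume $<\eps$ such that $\pb(\cU)<\eps$.
\end{thm}

\begin{remarks}
(i) Nothing is assumed about the class $[\omega]$ or the topology of $M$.

(ii) The theorem also contradicts \eqref{e:strong}, but it says much more. To contradict \eqref{e:strong} it would suffice to let $e(\cU)$ tend to zero while $\pb(\cU)$ stays bounded. That would leave Question~\ref{q:weak} open.

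(iii) By \cite{EPZ07}, the number of sets must tend to infinity as $\eps\to0$. We do not estimate it.
\end{remarks}

\subsection{Covers by balls}
Displaceable sets can have complicated topology, and one may hope that a lower bound survives for the simplest covers. The results on surfaces are in fact results on covers by discs \cite{BLT20,Pa18,SL19}. Lalonde and Payette \cite{LP17} proposed to study Poisson non-commutativity as a function of the capacity of the covering balls. For finite covers, this is the function
\[
\pb_B(c)=\inf\bigl\{\pb(\cU)\ \big|\ \cU \text{ consists of symplectic images of } B^{2n}(c)\bigr\},
\]
defined whenever the open ball $B^{2n}(c)$ of capacity $c$ embeds into $M$.

\begin{question}\label{q:balls}
Is $\pb_B(c)$ positive for small $c$?
\end{question}

On surfaces, $\pb_B(c)$ grows like $1/c$ as $c\to0$.

\begin{thm}\label{t:balls}
Assume that $2n\ge4$ and that $M$ is simply connected. Then $\pb_B$ vanishes identically. The balls in the covers can be taken to be Hamiltonian images of any one given ball.
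\end{thm}

This applies to $\mathbb{C}P^n$ for $n\ge2$, to $S^2\times S^2$, and to K3 surfaces.

\subsection{Covers by copies of an open set}
Theorems~\ref{t:weak} and~\ref{t:balls} are instances of one statement. We say that an open set $O\subset M$ {\bf carries the fundamental group} if it is non-empty and connected and $\pi_1(O)\to\pi_1(M)$ is onto.

\begin{thm}\label{t:main}
Assume that $2n\ge4$, and let $O\subset M$ be an open set that carries the fundamental group. For every $\eps>0$ there are $\phi_1,\dots,\phi_r\in\Ham(M,\omega)$ and a partition of unity $f_1,\dots,f_r$ such that
\[
\supp f_i\subset\phi_i(O)\quad\text{for all } i,
\qquad
\sum_{i,j}\bigl|\{f_i,f_j\}\bigr|<\eps\quad\text{on } M .
\]
\end{thm}

\subsection{A general flexibility result}\label{ss:general}
Fix a Riemannian metric compatible with $\omega$. We measure barriers by their $W^{1,1}$-capacity. We call it size, to avoid confusion with symplectic capacities.

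\begin{definition}\label{d:size}
The {\bf size} of a compact set $A\subset M$ is
\[
\sz(A)=\inf\int_M\bigl(b+|db|\bigr)\,d\!\vol ,
\]
where $b$ runs over the smooth functions $M\to[0,1]$ that are equal to $1$ near $A$.
\end{definition}

Hypersurfaces have positive size, while compact submanifolds of codimension two have size zero.

\begin{thm}\label{t:flex}
Assume that $2n\ge4$, and let $O\subset M$ be an open set that carries the fundamental group. There is $v>0$ with the following property. For every compact set $N\subset M$ with $\vol N<v$ and every $\tau>0$, there are a compact set $A$ with $\sz(A)<\tau$ and $\phi\in\Ham(M,\omega)$ such that
\[
\phi(N\setminus A)\subset O .
\]
\end{thm}

It is important that $v$ does not depend on $\tau$. To deduce Theorem~\ref{t:main}, we start with a commuting partition of unity whose supports are thin layers around the level sets of one function. We then cut a barrier out of each layer. One cutoff near a barrier has a huge differential. But the average of the cutoffs over many positions of the barrier has a tiny differential, because the barrier has small size.

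\subsection{Related results and references}\ \par\medskip

\noindent{\bf Barriers.}
Lagrangian barriers were discovered by Biran \cite{Bi01}. Sackel, Song, Varolgunes and Zhu \cite{SSVZ24} asked how much must be removed from a ball before it can be squeezed, and Haim-Kislev, Hind and Ostrover \cite{HHO24} found symplectic barriers of codimension two.

The idea of our proof comes from the work of Opshtein and Schlenk \cite{OS24}. They remove from a $4$-ball a product of two fine grids, and show that the rest embeds into any connected symplectic $4$-manifold of larger volume. The reason is that the complement of the barrier is a thickening of a flexible object of lower dimension, in their case a symplectic surface. It suffices to embed this object, and exactness is obtained by adjusting its periods.

We follow this scheme, with one change. Their embeddings are obtained by conjugating Liouville flows, and they are not produced as restrictions of Hamiltonian diffeomorphisms. We need ambient isotopies, in every dimension. We therefore do not use Liouville polarisations, and our flexible object consists of small blocks joined by arcs. The essential part of the barrier is again a product of grids, see Lemma~\ref{l:bridge}. In dimension four this part is Lagrangian.

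\medskip
\noindent{\bf Lower bounds for $\pb$.}
In higher dimensions, lower bounds are due to Entov--Polterovich--Zapolsky \cite{EPZ07}, Polterovich \cite{Po14}, Seyfaddini \cite{Se15}, Ishikawa \cite{Is16}, Tanny \cite{Ta21} and Buhovsky--Tanny \cite{BT22}. They all decay with the number of sets or with the degree of the cover. Those in \cite{Se15,Is16} concern covers by balls and by convex domains. Theorems~\ref{t:weak} and~\ref{t:balls} show that such a decay is unavoidable. There is also a lower bound for covers by sets of small diameter \cite{BLT20}, so some of our balls must be long and thin. A different contrast between dimension two and higher dimensions, for $L^p$-norms of Poisson brackets, was found by Samvelyan \cite{Sa16}.

\medskip
\noindent{\bf The constructions.}
Rearranging small cubes goes back to Katok \cite{Ka73}, and was applied to covers by balls by Rudyak and Schlenk \cite{RS07}. The thin necks and lifts in Lemma~\ref{l:bridge} are modelled on symplectic folding \cite{LM95,Sch05}. Lemma~\ref{l:arcs} is a simple case of Gromov's $h$-principle for subcritical isotropic embeddings, see \cite{EM02}. The facts on $W^{1,1}$-capacity in Lemma~\ref{l:size} are classical.

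\medskip
\noindent{\bf Organisation of the paper.}
Section~\ref{s:thin} shows that sets of small size can be avoided by partitions of unity with small differentials. Section~\ref{s:moves} describes three Hamiltonian moves. They are combined in Section~\ref{s:flex} to prove Theorem~\ref{t:flex}. The other theorems are deduced in Section~\ref{s:pb}.

\medskip
\noindent{\bf Notation and conventions.}
\begin{itemize}
\item From now on $2n\ge4$.
\item The norm $\|\cdot\|$ is the uniform norm, and $\cH^{2n-1}$ is the Hausdorff measure. Since the metric is compatible with $\omega$, we have $|\{f,g\}|\le|df|\,|dg|$.
\item Darboux coordinates are written $(q,p,z)\in\R\times\R\times\R^{2n-2}$, with $\omega=dq\wedge dp+\omega_0$.
\item Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$. Thus $\dot q=\partial_pH$ and $\dot p=-\partial_qH$, and the function $z\mapsto\omega_0(\zeta,z)$ generates the translation by $\zeta$.
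\item The {\bf displacement energy} of a set is the infimum of the Hofer norms of the Hamiltonian diffeomorphisms that displace its closure. It is invariant under $\Ham(M,\omega)$.
\end{itemize}

\section{Sets of small size}\label{s:thin}

\subsection{Elementary properties}

\begin{lemma}\label{l:size}
Let $A,A_1,A_2\subset M$ be compact.
\begin{itemize}
\item[(i)] If $A\subset A_1\cup A_2$, then $\sz(A)\le\sz(A_1)+\sz(A_2)$.
\item[(ii)] If $\sz(A)<\tau$, then $A$ has a compact neighbourhood of size $<\tau$.
\item[(iii)] We have $\sz(A)\le C_0\,\cH^{2n-1}(A)$, with $C_0$ independent of $A$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $b_1,b_2$ be test functions for $A_1,A_2$. Then $b=1-(1-b_1)(1-b_2)$ is a test function for $A$, with $b\le b_1+b_2$ and $|db|\le|db_1|+|db_2|$. For (ii), note that a test function for $A$ is also one for a small compact neighbourhood of $A$. For (iii), a radial cutoff shows that a closed ball of small radius $r$ has size at most a constant times $r^{2n-1}$. Cover $A$ by finitely many small balls and apply~(i).
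\end{proof}

\subsection{Averaging over the position of a barrier}\label{ss:family}
Choose functions $H_1,\dots,H_k$ whose Hamiltonian vector fields span every tangent space of $M$. For $t\in\R^k$, let $\psi_t$ be the time-one map of $\sum_jt_jH_j$. If $P\subset\R^k$ is a sufficiently small closed ball around $0$, then
\begin{equation}\label{e:family}
\begin{gathered}
P\to M,\ t\mapsto\psi_t(x),\ \text{ is a submersion for every } x\in M,\\
\text{and }\ \|d\psi_t\|\le2\ \text{ for all } t\in P .
\end{gathered}
\end{equation}

\begin{proposition}\label{p:average}
Let $K,N\subset M$ be compact with $K\subset\Int N$, and let $\eta>0$. There is $\tau>0$ with the following property. For every compact set $A$ with $\sz(A)<\tau$, there are a partition of unity $g_1,\dots,g_r$ on $M$ and $\psi_1,\dots,\psi_r\in\Ham(M,\omega)$ such that
\[
\sum_i|dg_i|\le\eta
\qquad\text{and}\qquad
\psi_i(K\cap\supp g_i)\subset N\setminus A\quad\text{for all } i .
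\]
\end{proposition}

\begin{proof}
Shrink $P$ so that $\psi_t(K)\subset N$ for all $t\in P$. Let $\nu$ be a probability measure with a smooth density compactly supported in $\Int P$. By \eqref{e:family}, the image of $\nu$ under $t\mapsto\psi_t(x)$ has a smooth density on $M$, which depends smoothly on $x$. Hence these densities are bounded by a constant $C$ independent of $x$. Set $\tau=\min\{1/(6C),\,\eta/(12C)\}$.

Given $A$, choose $b$ as in Definition~\ref{d:size} with $\int_M(b+|db|)\,d\!\vol<\tau$. Then for all $x\in M$,
\[
\int_P\Bigl(b\circ\psi_t+|d(b\circ\psi_t)|\Bigr)(x)\,d\nu(t)
\ \le\ 2\int_P\bigl(b+|db|\bigr)(\psi_t(x))\,d\nu(t)\ \le\ 2C\tau .
\]
The first integrand is uniformly continuous on $P\times M$. We thus find $t_1,\dots,t_r\in P$ and weights $\nu_i>0$ with sum $1$ such that, writing $\psi_i$ for $\psi_{t_i}$,
\[
\sum_i\nu_i\Bigl(b\circ\psi_i+|d(b\circ\psi_i)|\Bigr)\le3C\tau\quad\text{on } M .
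\]
Put $u_i=\nu_i(1-b\circ\psi_i)$ and $u=\sum_iu_i$. Then $u\ge\frac12$ and $\sum_i|du_i|\le3C\tau$. The functions $g_i=u_i/u$ form a partition of unity, and
\[
\sum_i|dg_i|\ \le\ \frac{\sum_i|du_i|+|du|}{u}\ \le\ 12C\tau\ \le\ \eta .
\]
Since $b=1$ near $A$, the set $\psi_i(\supp g_i)$ is disjoint from $A$.
\end{proof}

\section{Some explicit Hamiltonian moves}\label{s:moves}

If we were allowed to cut along hypersurfaces, Theorem~\ref{t:flex} would be easy, as we show in \S\ref{ss:cut}. But hypersurfaces have positive size. In \S\ref{ss:bridge} we replace a cut by a barrier of codimension two, at the price of a thin bridge across the cut. In \S\ref{ss:arcs} we move the bridges.

\subsection{Cutting along hypersurfaces}\label{ss:cut}
To keep the cuts tame, we use two published facts.
\begin{itemize}
\item Every symplectic manifold has a real analytic structure, compatible with its smooth structure, for which the symplectic form is analytic \cite{KL00}. Analytic Darboux charts then exist around every point.
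\item In compact analytic manifolds, the class of subanalytic sets is stable under finite unions, intersections, complements, products and projections. It contains the image of a bounded semialgebraic set under an analytic map defined near its closure. Every closed subanalytic set is a finite disjoint union of analytic submanifolds, called strata, such that the frontier of each stratum is a union of strata of smaller dimension \cite{BM88,Ha75}.
\end{itemize}

\begin{proposition}\label{p:cut}
Let $B\subset M$ be a non-empty open set. There is $v>0$ such that for every compact set $N$ with $\vol N<v$ there are compact sets $\Theta'\subset\Theta\subset M$ with the following properties.
\begin{itemize}
\item[(i)] $\cH^{2n-1}(\Theta')=0$, and $\Theta\setminus\Theta'$ is a smooth embedded hypersurface.
\item[(ii)] Every compact subset of $N\setminus\Theta$ is mapped into $B$ by some Hamiltonian diffeomorphism.
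\end{itemize}
\end{proposition}

\begin{proof}
By a cube we mean the image of $(0,a)^{2n}$ under an analytic Darboux chart defined near $[0,a]^{2n}$. Since $M$ is compact and connected, there is a sequence of cubes $U_1,\dots,U_m$, with repetitions allowed, that covers $M$ and is such that the sets
\[
G_j=U_j\cap U_{j+1}\quad(j<m),\qquad G_m=U_m\cap B
\]
are non-empty. Let $v$ be the smallest volume of a $G_j$.

\medskip
\noindent{\bf Step 1: Sweeping $N$ into $B$.}
Starting from $N_0=N$, we construct compact sets $N_j$ with
\begin{equation}\label{e:sweep}
\vol N_j\le\vol N,\qquad N_j\subset G_j\cup\bigl(M\setminus(U_1\cup\dots\cup U_j)\bigr).
\end{equation}
Subdivide $\overline U_j$ into congruent closed subcubes. Since $\vol N_{j-1}<\vol G_j$, for a fine subdivision there are at least as many subcubes contained in $G_j$ as there are subcubes meeting $N_{j-1}$. Choose a permutation of the subcubes that takes each one meeting $N_{j-1}$ to one contained in $G_j$.

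Let $\Theta_j$ be the union of the boundaries of the subcubes. Let $T_j$ be the symplectomorphism of $M\setminus\Theta_j$ that realises the permutation by translations in the chart and is the identity outside $\overline U_j$. Define $N_j$ as the closure of $T_j(N_{j-1}\setminus\Theta_j)$. Taking the closure only adds points of the null set $\Theta_j$. Since $G_{j-1}\subset U_j$ for $j>1$, we obtain \eqref{e:sweep}. In particular, $N_m\subset B$.

Let $\Theta$ be the complement of the open set on which $T=T_m\circ\dots\circ T_1$ is defined. Then $T(N\setminus\Theta)\subset B$. The sets $\Theta_j$ and the graphs of the maps $T_j$ are subanalytic, so $\Theta$ is subanalytic. It has volume zero, so its strata have dimension at most $2n-1$. Let $\Theta'$ be the union of the strata of dimension at most $2n-2$. This gives~(i).

\medskip
\noindent{\bf Step 2: Realising $T$ on compact sets.}
For (ii), it suffices to show that on every compact subset of $M\setminus\Theta_j$, the map $T_j$ agrees with a Hamiltonian diffeomorphism. We may assume that $T_j$ exchanges two adjacent subcubes, since such transpositions generate all permutations.

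The union of the two subcubes is a product $R\times R'$. Here $R$ is a rectangle made of two squares in a symplectic coordinate plane, and $R'$ is a cube in the other coordinates. In the interior of each square take a concentric closed square, both of the same area and as large as we wish. There is a compactly supported diffeomorphism of $\Int R$ that exchanges neighbourhoods of these two smaller squares by translations. Their complement is connected, so by Moser's argument we can make it area preserving. A compactly supported area preserving diffeomorphism of an open disc is Hamiltonian. Multiply its Hamiltonian function by a cutoff function on $\Int R'$ that equals $1$ on a sufficiently large compact set. The resulting time-one map is as required.
\end{proof}

\subsection{Bridges}\label{ss:bridge}
Fix $\ell>0$ and $0<a'<a$, and choose $d>0$ so small that
\begin{equation}\label{e:d}
\frac{a'}a<1-\frac{3d}\ell .
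\end{equation}
In $\R^{2n}$, with $q$ as the first coordinate, consider
\[
Z=[-\ell,\ell]\times[-a,a]^{2n-1},\qquad
Z'=[-\ell,\ell]\times[-a',a']^{2n-1},\qquad
I=[-d,d]\times\{0\}.
\]
The next lemma says that, once a barrier is removed from the wall $\{q=0\}$, all of $Z'$ can be made to cross the slab $\{|q|\le d\}$ through an arbitrarily thin tube around the arc $I$.

\begin{lemma}\label{l:bridge}
For every neighbourhood $V$ of $I$ there is a finite union $\Gamma\subset\R^{2n-2}$ of hyperplanes with the following property. For every neighbourhood $U$ of
\[
E=\{(q,p,z)\in Z'\mid q=0,\ z\in\Gamma\}
\]
there is a Hamiltonian diffeomorphism $\phi$, generated by a function with compact support in $\Int Z$, such that
\[
\phi(Z'\setminus U)\cap\{|q|\le d\}\ \subset\ V .
\]
\end{lemma}

\begin{proof}
Write $Q=[-a',a']^{2n-2}$. By \eqref{e:d} we can fix $\theta$ with $a'/a<\theta<1-3d/\ell$. Fix a function of $(p,z)$ with compact support in $(-a,a)^{2n-1}$ that equals $1$ near $[-a'/\theta,a'/\theta]\times Q$. All Hamiltonians below are tacitly multiplied by this function. The trajectories that we follow stay where it equals~$1$.

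We make the following choices, in this order.
\begin{itemize}
\item A number $\sigma\in(0,a')$ with $[-d,d]\times[-\sigma,\sigma]^{2n-1}\subset V$.
\item A subdivision of $Q$ into cubes $Q_1,\dots,Q_m$ of side at most $\sigma$, and non-zero points $\zeta_i\in Q_i$. We set $u_i(z)=\omega_0(\zeta_i,z)$.
\item A function $\kappa(q)$ supported in $(-3d,3d)$ with $\kappa(q)=-q$ on $[-2d,2d]$.
\item A function $\lambda(q)$ with values in $[0,1]$, supported in $(-2d,2d)$, with $\lambda=1$ on $[-d,d]$.
\item A number $\beta>0$ with $(m+1)\beta\|\kappa'\|\le\sigma$. Note that $\|\kappa'\|\ge1$.
\item A number $s>0$ with $s\|\lambda'\|\le\beta/8$.
\end{itemize}
Let $\Gamma$ consist of the hyperplanes containing the facets of the $Q_i$, together with those hyperplanes $\{u_i=ks\}$, $k\in\Z$, that meet $Q$.

Given $U$, choose $w\in(0,3d)$ so small that $a'w/(3d)\le\beta/8$ and that $U$ contains all points of $Z'$ with $|q|\le w$ and $\dist(z,\Gamma)\le w$. The sets
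\[
Q_i^w=\{z\in Q_i\mid\dist(z,\Gamma)\ge w\}
\]
are compact and pairwise disjoint.

\medskip
\noindent{\bf Step 1: Stretching the neck.}
Since $\ell-3d>\theta\ell$, there is a diffeomorphism $g$ of $\R$, with compact support in $(-\ell,\ell)$, such that
\[
g'\ge\theta,\qquad g(q)=\frac{3d}{w}\,q\quad\text{for } |q|\le w .
\]
The diffeomorphisms $g_t=(1-t)\,\mathrm{id}+tg$ also satisfy $g_t'\ge\theta$. Their lifts
\[
(q,p,z)\mapsto\bigl(g_t(q),\,p/g_t'(q),\,z\bigr)
\]
are generated by the Hamiltonian $p\cdot(\partial_tg_t)(g_t^{-1}(q))$, and they keep $Z'$ inside $\{|p|\le a'/\theta,\ z\in Q\}$. Let $\phi_1$ be the time-one map. A point of $\phi_1(Z'\setminus U)$ with $|q|\le3d$ comes from a point with $|q|\le w$. It therefore satisfies
\begin{equation}\label{e:step1}
|p|\le\beta/8\qquad\text{and}\qquad z\in Q_i^w\ \text{ for some } i .
\end{equation}

\medskip
\noindent{\bf Step 2: Lifting the strands to different heights.}
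Choose a smooth function $\mu(z)$ that equals $i$ near $Q_i^w$, for each $i$. Let $\phi_2$ be the time-one map of $\beta\,\kappa(q)\mu(z)$. It fixes all points with $|q|\ge3d$. A point as in \eqref{e:step1} moves along
\[
t\mapsto\bigl(q,\ p-t\,i\beta\,\kappa'(q),\ z\bigr),
\]
and its $p$-coordinate stays in $[-\sigma,\sigma]$. Hence every point of $\phi_2\phi_1(Z'\setminus U)$ with $|q|\le2d$ satisfies
\begin{equation}\label{e:step2}
|p-i\beta|\le\beta/8\qquad\text{and}\qquad z\in Q_i^w\ \text{ for some } i .
\end{equation}

\medskip
\noindent{\bf Step 3: Gathering the strands.}
The compact set $\bigcup_iu_i(Q_i^w)\subset\R$ is disjoint from $s\Z$. So there is a smooth $s$-periodic function $S$ with $|S|\le s$ and $S'=1$ near this set. Let $\chi$ be a function supported in $(-\beta/2,\beta/2)$ that equals $1$ on $[-\beta/3,\beta/3]$. Let $\phi_3$ be the time-one map of
\[
H(q,p,z)=-\lambda(q)\sum_{i=1}^m\chi(p-i\beta)\,S\bigl(u_i(z)\bigr).
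\]
It fixes all points with $|q|\ge2d$. We claim that a point as in \eqref{e:step2} moves along
\begin{equation}\label{e:step3}
t\mapsto\Bigl(q,\ p+t\lambda'(q)S(u_i(z)),\ z-t\lambda(q)\zeta_i\Bigr),\qquad 0\le t\le1 .
\end{equation}
Indeed, along this path the $p$-coordinate stays within $\beta/4$ of $i\beta$, so near the path we have $H=-\lambda(q)S(u_i(z))$. The function $u_i$ is constant along the path because $u_i(\zeta_i)=0$, and $S'=1$ at its value. Finally, the $z$-coordinate stays in the convex set $Q$, because it lies on the segment from $z$ to $z-\zeta_i\in[-\sigma,\sigma]^{2n-2}$. Thus \eqref{e:step3} solves Hamilton's equations.

For $|q|\le d$, the end point of \eqref{e:step3} has $|p|\le(m+1)\beta\le\sigma$, and its $z$-coordinate is $z-\zeta_i$. So it lies in $V$. The map $\phi=\phi_3\phi_2\phi_1$ is as required.
\end{proof}

\subsection{Arcs}\label{ss:arcs}

\begin{lemma}\label{l:arcs}
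Let $O\subset M$ be an open set that carries the fundamental group, let $B\subset O$ be a smoothly embedded closed ball, and let $Y\subset\Int B$ be compact. Let $J\subset M$ be a finite disjoint union of smooth compact arcs with end points in $Y$. Then there is a Hamiltonian diffeomorphism that fixes $Y$ pointwise and maps $J$ into $O$.
\end{lemma}

\begin{proof}
After shrinking $B$ slightly, we may assume that $\partial B$ is transverse to $J$. Then $J\setminus\Int B$ consists of finitely many arcs with ends on $\partial B$.

Removing a ball from a connected manifold of dimension at least three leaves it connected and does not change its fundamental group. Hence each of these arcs is homotopic in $M\setminus\Int B$, relative to its ends, to a path in $O\setminus\Int B$. We can take the homotopies to be stationary near the ends and to move the rest of the arcs in $M\setminus B$. Since $2n\ge4$, a generic such homotopy of the union of the arcs is an isotopy.

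We now correct the actions. Let $\gamma_t$ be the isotopy of one of the arcs, and let
\[
F(t)=\int_0^t\!\!\int\omega(\partial_{t'}\gamma_{t'},\partial_s\gamma_{t'})\,ds\,dt'
\]
be the area that it sweeps out. Choose a small Darboux chart in $O\setminus B$ around a stationary point of this arc. We can arrange that at all times the chart meets the union of the arcs only in a stationary segment, and that this segment is the $q$-axis. Let $(x,y)$ be a pair of conjugate coordinates among the $z$-coordinates. Replace the segment by the graph
\[
x=\alpha\,\rho(q)\cos kq,\qquad y=\alpha'\rho(q)\sin kq ,
\]
where $\rho\ne0$ is a fixed bump function and the remaining coordinates are zero. As $(\alpha,\alpha')$ varies from $(0,0)$, this graph sweeps out the area $\int x\,dy=c_k\,\alpha\alpha'$, and $c_k\to\infty$ as $k\to\infty$.

First increase $\alpha$ from $0$ to a small value $\alpha_0$, with $\alpha'=0$. This sweeps out no area. Then run the isotopy $\gamma_t$ with $\alpha'=-F(t)/(c_k\alpha_0)$. For large $k$ the graph stays in the chart. Doing this for each arc, we obtain an isotopy that ends in $O$, is stationary near the ends, and for which each arc sweeps out zero area at all times. We denote it again by $\gamma_t$.

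The restriction of the covector field $\omega(\partial_t\gamma_t,\cdot)$ to each arc now has a primitive that vanishes near both ends. Extend these primitives to functions $H_t$ on $M$, smooth in $t$ and supported in $M\setminus B$, such that $dH_t=\omega(\partial_t\gamma_t,\cdot)$ at all points of the arcs. The flow of $H_t$ fixes $B$ and induces the isotopy.
\end{proof}

\section{Hamiltonian flexibility off a barrier}\label{s:flex}

\noindent{\bf Proof of Theorem~\ref{t:flex}.}
Fix a smoothly embedded closed ball $B\subset O$, and let $v$ be the constant of Proposition~\ref{p:cut} for $\Int B$. Let $N$ be compact with $\vol N<v$, and let $\tau>0$. Choose a compact neighbourhood $N^+$ of $N$ with $\vol N^+<v$. Let $\Theta'\subset\Theta$ be the sets that Proposition~\ref{p:cut} provides for $N^+$.

\medskip
\noindent{\bf Step 1: Reduction to disjoint flat cuts.}
By Lemma~\ref{l:size}, the set $\Theta'$ has a compact neighbourhood $A'$ with $\sz(A')<\tau/4$. The set $K=(\Theta\cap N)\setminus\Int A'$ is a compact subset of the hypersurface $\Theta\setminus\Theta'$. A function with non-zero differential can be locally completed to Darboux coordinates. So $K$ is covered by finitely many Darboux charts, contained in $N^+$, in which $\Theta=\{q=0\}$. We take them so small that these pieces of $\Theta$ have finite measure.

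An open subset of $\R^{2n-1}$ of finite measure can be filled, up to arbitrarily small measure, by finitely many disjoint closed cubes. We apply this in one chart after the other, each time to the complement of the cubes already chosen. This yields pairwise disjoint closed $(2n-1)$-cubes $F_1,\dots,F_r\subset\Theta$ such that
\[
C_0\,\cH^{2n-1}\Bigl(K\setminus\bigcup_k\mathring F_k\Bigr)<\tau/4 ,
\]
where $\mathring F_k$ is the interior of $F_k$ in $\Theta$. By Lemma~\ref{l:size}, the compact set $(\Theta\cap N)\setminus\bigcup_k\mathring F_k$ has a compact neighbourhood $A_1$ with $\sz(A_1)<\tau/2$. The compact set $N'=N\setminus\Int A_1$ satisfies
\begin{equation}\label{e:Nprime}
N'\cap\Theta\ \subset\ \bigcup_k\mathring F_k .
\end{equation}

After a translation of its chart, $F_k=\{0\}\times[-a_k,a_k]^{2n-1}$. For small $\ell$, the boxes
\[
Z_k=[-\ell,\ell]\times[-a_k,a_k]^{2n-1}
\]
are pairwise disjoint, lie in $N^+$, and satisfy $Z_k\cap\Theta=F_k$. By \eqref{e:Nprime} and compactness, after decreasing $\ell$ there are $a_k'<a_k$ such that
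\[
N'\cap Z_k\ \subset\ Z_k':=[-\ell,\ell]\times[-a_k',a_k']^{2n-1}.
\]
Choose $d_k$ as in \eqref{e:d}, and let $I_k=[-d_k,d_k]\times\{0\}\subset Z_k$.

\medskip
\noindent{\bf Step 2: Moving the blocks and the arcs.}
Consider the compact set
\[
Y=\Bigl(N'\setminus\bigcup_k\Int Z_k\Bigr)\ \cup\ \bigcup_k\bigl(Z_k\cap\{|q|\ge d_k\}\bigr).
\]
By \eqref{e:Nprime}, it lies in $N^+\setminus\Theta$. Proposition~\ref{p:cut} gives $\psi'\in\Ham(M,\omega)$ with $\psi'(Y)\subset\Int B$. The arcs $\psi'(I_k)$ are disjoint and have their end points in $\psi'(Y)$. Composing $\psi'$ with the map of Lemma~\ref{l:arcs}, we obtain $\psi\in\Ham(M,\omega)$ such that the open set $V=\psi^{-1}(O)$ satisfies
\[
Y\cup I_1\cup\dots\cup I_r\ \subset\ V .
\]

\medskip
\noindent{\bf Step 3: Fitting the bridges into $V$.}
Apply Lemma~\ref{l:bridge} in each box $Z_k$, with the neighbourhood $V$ of $I_k$. We obtain compact sets $E_k\subset F_k$ of codimension two in $M$. By Lemma~\ref{l:size}, their union has a compact neighbourhood $A_2$ with $\sz(A_2)<\tau/2$. Let $\phi_k$ be the map that Lemma~\ref{l:bridge} provides for this neighbourhood, extended by the identity. Let $\phi'=\phi_1\circ\dots\circ\phi_r$, and set $A=A_1\cup A_2$. Then $\sz(A)<\tau$.

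Let $x\in N\setminus A$, so that $x\in N'$. If $x$ lies in no box, then $\phi'(x)=x\in Y$. If $x\in Z_k$, then $x\in Z_k'\setminus A_2$. The point $\phi'(x)\in Z_k$ then either has $|q|\ge d_k$ and lies in $Y$, or has $|q|\le d_k$ and lies in $V$ by Lemma~\ref{l:bridge}. In all cases $\phi'(x)\in V$. Hence $\phi=\psi\circ\phi'$ maps $N\setminus A$ into $O$. \qed

\section{Almost commuting partitions of unity}\label{s:pb}

\noindent{\bf Proof of Theorem~\ref{t:main}.}
Let $v$ be the constant of Theorem~\ref{t:flex} for $O$, and let $h$ be a Morse function on $M$. Its level sets have volume zero, so each of them has a compact neighbourhood of volume $<v$. Hence there is a finite smooth partition of unity $\{\rho_\alpha\}$ on the interval $h(M)$ such that each set $K_\alpha=\supp(\rho_\alpha\circ h)$ has a compact neighbourhood $N_\alpha$ with $\vol N_\alpha<v$. Put $R=\bigl\|\sum_\alpha|\rho_\alpha'|\bigr\|$, and choose $\eta>0$ with
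\[
2R\,\|dh\|\,\eta+\eta^2<\eps .
\]

For each $\alpha$, let $\tau_\alpha$ be the constant of Proposition~\ref{p:average} for $K_\alpha$, $N_\alpha$ and $\eta$. Theorem~\ref{t:flex} gives a compact set $A_\alpha$ with $\sz(A_\alpha)<\tau_\alpha$ and a Hamiltonian diffeomorphism $\phi_\alpha$ with $\phi_\alpha(N_\alpha\setminus A_\alpha)\subset O$. Proposition~\ref{p:average} then gives a partition of unity $\{g_{\alpha i}\}_i$ and Hamiltonian diffeomorphisms $\psi_{\alpha i}$. Define
\[
f_{\alpha i}=(\rho_\alpha\circ h)\,g_{\alpha i}.
\]
These functions form a partition of unity, and
\[
\supp f_{\alpha i}\ \subset\ K_\alpha\cap\supp g_{\alpha i}\ \subset\ (\phi_\alpha\circ\psi_{\alpha i})^{-1}(O).
\]

It remains to estimate the brackets. We have $df_{\alpha i}=c_{\alpha i}\,dh+\xi_{\alpha i}$, where
\[
c_{\alpha i}=(\rho_\alpha'\circ h)\,g_{\alpha i},\qquad \xi_{\alpha i}=(\rho_\alpha\circ h)\,dg_{\alpha i}.
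\]
At every point, $\sum_{\alpha,i}|c_{\alpha i}|\le R$ and $\sum_{\alpha,i}|\xi_{\alpha i}|\le\eta$. Since $\{h,h\}=0$,
\[
\bigl|\{f_{\alpha i},f_{\beta j}\}\bigr|\ \le\ |c_{\alpha i}|\,|dh|\,|\xi_{\beta j}|+|c_{\beta j}|\,|dh|\,|\xi_{\alpha i}|+|\xi_{\alpha i}|\,|\xi_{\beta j}| .
\]
The sum over all indices is at most $2R\|dh\|\eta+\eta^2<\eps$. \qed

\medskip
By the triangle inequality, the cover $\{\phi_i(O)\}$ in Theorem~\ref{t:main} has $\pb<\eps$. It only remains to choose $O$.

\medskip
\noindent{\bf Proof of Theorem~\ref{t:balls}.}
If $M$ is simply connected, then every symplectically embedded ball carries the fundamental group. Apply Theorem~\ref{t:main} to it. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{t:weak}.}
Let $G$ be the $1$-skeleton of a smooth triangulation of $M$, and consider the family $\psi_t$, $t\in P\subset\R^k$, of \S\ref{ss:family}. For any two edges $\gamma,\gamma'$ of $G$, the map $P\times\gamma\to M$, $(t,x)\mapsto\psi_t(x)$, is a submersion by \eqref{e:family}. The preimage of $\gamma'$ thus has dimension $k+2-2n<k$, and its projection to $P$ is a null set. Hence $\psi_t(G)\cap G=\emptyset$ for almost all $t\in P$.

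Take such a $t$ so close to $0$ that $\psi_t$ has Hofer norm $<\eps$. Let $O$ be a connected open neighbourhood of $G$, so thin that $\vol O<\eps$ and that $\psi_t$ displaces $\overline O$. This set carries the fundamental group. All its Hamiltonian images have volume and displacement energy $<\eps$, so Theorem~\ref{t:main} gives the required cover. \qed

\medskip
\noindent{\bf An illustration.}
The following example is not used in the proofs. It shows why Theorem~\ref{t:balls} is compatible with Lagrangian rigidity. Let $L\subset S^2\times S^2$ be the product of the equators, which is not displaceable, and let $D^*_\delta L$ be a Weinstein neighbourhood of radius $\delta$. We want to cover it by balls of a small capacity $c$.

Fix a closed disc $D\subset L$, and let $D_w\subset D$ be the concentric disc of radius $w$. The punctured torus $L\setminus\Int D$ can be moved into any neighbourhood of a figure eight by the cotangent lift of an isotopy of $L$. By Lemma~\ref{l:arcs}, the figure eight can be moved into a ball of capacity $c$. So the part of $D^*_{2\delta}L$ over $L\setminus\Int D$ lies in such a ball, for some $\delta>0$.

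For every small $w$ there is a radial isotopy of $L$ that expands $D_w$ to $D$ and shrinks no tangent vector by more than a factor $2$. Its cotangent lift shows that the part of $D^*_\delta L$ over $L\setminus\Int D_w$ also lies in a ball of capacity $c$. Here $\delta$ does not depend on $w$, and the barrier is a single cotangent fibre.

Now translate $D_w$ around the torus. A cutoff at $D_w$ has a differential of order $1/w$ on a set of area of order $w^2$. Averaging over the translates therefore gives a partition of unity with $\sum_i|dg_i|$ of order $w$. Its brackets with the cutoffs in the fibre direction are of order $w/\delta$, which tends to zero with $w$. None of the balls contains $L$, since each misses a small disc of it. On a surface, the torus is replaced by a circle and the disc by an interval of length $w$. The same average is then of order $1$, in agreement with \cite{BLT20}.

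\end{document}
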